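\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rk}}

\title{\LARGE\bf Stochastic Scheduling on Parallel Machines:\\ A Sublogarithmic Approximation via Information and Lagrangian Relaxations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We schedule $n$ jobs with independent random sizes on $m$ identical machines, without preemption, to minimize the expected total completion time. For arbitrary distributions, the best published distribution-free approximation ratio is $O(\log^2 n+m\log n)$, and policies that follow a fixed list must lose a logarithmic factor. We give a deterministic polynomial-time policy whose ratio is $O(\sqrt{\log n}\,(\log\log n)^2)$ for all distributions and every $m$. The policy adapts to the jobs in process by never running two conflicting jobs together. We compare it with the sum of two dual bounds, one from a Lagrangian relaxation of the machine constraint and one from an information relaxation that reveals the horizon. We also show that this sum can be below the optimal cost by a factor $\Omega(\sqrt{\log n})$, which determines its worst-case gap up to a factor $O((\log\log n)^2)$.
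\end{abstract}

A basic model of scheduling under uncertainty has $n$ jobs with independent random sizes and $m$ identical machines. A job cannot be interrupted, its size becomes known when it ends, and the cost is the expected sum of completion times. Sorting by expected size is optimal on one machine \cite{rothkopf}, and on several machines if the sizes are stochastically ordered \cite{wvw}. In general, computing the optimal cost is \#P-hard \cite{mpuz}. A main difficulty is that a few unexpectedly long jobs can block all the machines. This event may be rare and still account for most of the cost.

Approximation guarantees for this problem go back to \cite{msu}. That work and its successors (see, e.g., \cite{ssu,js}) give ratios linear in $\Delta$, the largest squared coefficient of variation of a size. For general distributions, the best ratio independent of $\Delta$ that we know of is $O(\log^2n+m\log n)$, due to \cite{imp}. Whether the dependence on both $\Delta$ and $m$ can be overcome is the central question of \cite{gmz}. Progress since has concerned Bernoulli jobs, whose sizes are revealed as soon as they start: a ratio $\tilde O(\sqrt m)$ in \cite{gmz}, a quasi-polynomial $O(\log n)$-approximation in \cite{ahsu}, and a quasi-polynomial approximation scheme in \cite{hwang}. The policies of \cite{imp,gmz} start the jobs in a fixed order, and \cite{hwang} shows that such list policies lose a logarithmic factor. In this paper we remove the dependence on $\Delta$ and $m$ for arbitrary distributions, with a ratio below that logarithmic barrier.

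Our lower bounds resemble the scheme that Ye, Zhu and Zhou \cite{yzz} developed for weakly coupled dynamic programs, building on \cite{rogers,bss}. They combine a Lagrangian relaxation with an information relaxation in which the horizon is revealed in advance. Their penalty comes from a supersolution, so that the inner problem is bounded in every scenario; we state our information relaxation bound in this form. Scheduling is not considered in \cite{yzz}. Information relaxation was applied to it in \cite{bb} to study the expected-size rule. Our penalty is different: it counts the machines lost to jobs that outlast the horizon.

Processing the jobs in geometrically shrinking batches, and postponing those most likely to be long, are ideas from \cite{imp,gmz}. Doing this separately for each of $\log n$ time scales costs a factor $\log n$. The new ingredient is to keep risky jobs apart instead of postponing all of them. Two jobs conflict if the product of their risk ranks is small, and our policy never runs two conflicting jobs together. A Cauchy--Schwarz inequality for Poisson tails then turns $\log n$ into roughly $\sqrt{\log n}$.

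The paper makes three contributions.
\begin{enumerate}
\item We derive a closed-form information relaxation bound on the cost of every adaptive policy.
\item We construct a deterministic polynomial-time policy within a factor $O(\sqrt{\log n}\,(\log\log n)^2)$ of the sum of this bound and the Lagrangian bound, and hence of the optimal cost.
\item We show that the optimal cost can exceed that sum by a factor $\Omega(\sqrt{\log n})$.
\end{enumerate}
We do not obtain a constant ratio, and we do not treat job weights or release dates.

Section \ref{sec:form} states the problem and its Lagrangian relaxation. Section \ref{sec:info} gives the information relaxation bound. Section \ref{sec:policy} constructs and analyzes the policy. Section \ref{sec:ex} contains two lower-bound examples, and Section \ref{sec:con} concludes. The Appendices contain the Poisson estimates and the analysis for many machines.

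\section{Formulation of the Stochastic Scheduling Problem}\label{sec:form}

\subsection{Problem Formulation}
The model and notation are as follows.
\begin{enumerate}
\item The jobs form the set $J=\{1,\dots,n\}$. Their sizes $X_j\ge0$ are independent. Each has finite support and is given by a list of rational values and probabilities.
\item Job $j$ runs during $[S_j,C_j)$, where $C_j=S_j+X_j$. It can start only on a free machine, even if its size turns out to be zero. The linking constraint is that at most $m$ jobs run at any time.
\item A policy may use everything observed so far, may randomize, and may leave machines idle. The optimal cost over all such non-anticipative policies is $V=\inf\E\sum_jC_j$.
\item We write $p_j(s)=P(X_j>s)$ and $p(B,s)=\sum_{j\in B}p_j(s)$ for $B\subseteq J$.
\item For $z\ge0$, let $\mu(s,z)$ be the sum of the numbers $p_j(s)$ after the $\lfloor z\rfloor$ largest are removed. Define $\kappa(s,z)$ in the same way from the numbers $\E\min(X_j,s)$.
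\item Let $\Gamma_b$ be a sum of $b$ independent unit exponential variables, with $\Gamma_0=0$. Put
$$Q(\nu)=P(\Gamma_m<\nu)=P(\mathrm{Poisson}(\nu)\ge m).$$
\item A number is \emph{dyadic} if it is an integer power of two. A \emph{level} is a dyadic $r$ with $2\le r<n$. We put $\lambda=\lceil\log_2n\rceil$ and $\eta=2^{-\lceil4\lambda/m\rceil}$, so that $\eta^m\le n^{-4}$. The symbol $\lesssim$ means at most an absolute constant times.
\end{enumerate}

We assume $2\le m<n$ and $n\ge16$. If $m=1$ we use \cite{rothkopf}. If $m\ge n$ or $n<16$, any policy without idling is within a constant factor. We scale time so that $\sum_j\E X_j=1$. Then $V\ge1$ and $p(J,s)\le1/s$. If $y\in[0,1]^n$ and $\sum_j(1-y_j)\le r$ for an integer $r$, then
\begin{equation}\label{eq:frac}
\sum_jy_jp_j(s)\ge\mu(s,r),\qquad\sum_jy_j\E\min(X_j,s)\ge\kappa(s,r).
\end{equation}

\subsection{Lagrangian Relaxation}
Charging a deterministic price for machine time decouples the jobs. We use the primal form of this relaxation, which is the continuous-time version of the linear program in \cite{ssu}. A \emph{relaxed schedule} gives each job a random start time $S_j$, independent of $X_j$, such that
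$$\sum_jP(S_j\le t<S_j+X_j)\le m\quad\text{for all }t\ge0.$$
The Lagrangian bound is $V^L=1+\inf\sum_j\E S_j$, the infimum being over relaxed schedules. Every policy induces a relaxed schedule, so $V^L\le V$.

For the analysis only, fix a relaxed schedule with $\sum_j\E S_j\le V^L$. Define
$$y_j(t)=P(S_j\le t),\qquad w(t)=\sum_j(1-y_j(t)),\qquad\gamma(t)=m-\sum_jy_j(t)p_j(2t).$$
Then $\int_0^\infty w\le V^L$. For a level $r$, let $t_r=\inf\{t:w(t)\le r/2\}$. For $y\in[0,1]^n$, let
$$G_y(a)=\int_0^a\Big(\sum_jy_jp_j(s)-m\Big)ds,\qquad G_y^*=\max_{a\ge0}G_y(a)=\int_0^\infty\Big(\sum_jy_jp_j(s)-m\Big)^+ds.$$
For a set $B$ of jobs, $G_B$ and $G_B^*$ refer to its indicator vector.

\begin{lemma}[Properties of the relaxed schedule]\label{lem:lag}
\begin{enumerate}
\item[(a)] $0\le\gamma\le m$, and $G^*_{y(t)}\le2\int_0^t\gamma(u)\,du$ for all $t$.
\item[(b)] $\sum_rr\,t_r\le4V^L$.
\end{enumerate}
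\end{lemma}
\begin{IEEEproof}
(a) A job with $S_j\le u$ and $X_j>2u$ is running at time $u$. Hence the expected number of jobs that run at time $u$ and have $X_j\le2u$ is at most $\gamma(u)$. Every job spends at least half of its processing time at times $u\ge X_j/2$. Therefore $\sum_j\E[X_j;C_j\le t]\le2\int_0^t\gamma$. For every $a$,
$$G_{y(t)}(a)+ma=\sum_j\E[\min(X_j,a);S_j\le t]\le\sum_j\E[X_j;C_j\le t]+ma.$$

(b) If $t<t_r$, then $r<2w(t)$. The dyadic numbers below $2w(t)$ sum to at most $4w(t)$. Integrate over $t$.
\end{IEEEproof}

\section{Information Relaxation-based Dual Bound}\label{sec:info}

\subsection{The Bound for a Revealed Horizon}
Let $W(t)$ be the number of jobs with $C_j>t$, so that $\sum_jC_j=\int_0^\infty W(t)\,dt$. We bound $\E W(t)$ separately for each horizon $t$. The scheduler may know $t$ and all the sizes, but is charged a penalty.

Fix $t$ and call job $j$ \emph{long} if $X_j>t$. Let $j_1,j_2,\dots$ be the order in which the jobs start. Among the first $k$ of them, let $m-b_k$ be the number of long jobs, and let $v_k$ be the sum of $p_j(t)$ over the others. Let $k^*$ be the first $k$ with $b_k=0$ or $k=n$. Define
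$$f(v)=\min\{i\in\{0,\dots,n\}:\mu(t,i)\le v\},\qquad\Phi(b,v)=\E f(v+\Gamma_b).$$
The penalty is
$$M=\sum_{k=1}^{k^*}\big(\Phi(b_k,v_k)-\bar\Phi_k\big),\qquad\bar\Phi_k=p\,\Phi(b_{k-1}-1,v_{k-1})+(1-p)\Phi(b_{k-1},v_{k-1}+p),$$
where $p=p_{j_k}(t)$ in the $k$-th term. Finally, put
$$\varphi(z)=\int_0^\infty Q(\mu(s,z))\,ds,\qquad V^I=\int_0^\infty\varphi(z)\,dz.$$

\begin{theorem}[Information Relaxation Bound]\label{thm:info}
\begin{enumerate}
\item[(a)] (Pathwise Bound) For all sizes and every feasible schedule, $W(t)-M\ge\Phi(m,0)$.
\item[(b)] (Weak Duality) Every non-anticipative policy has $\E M=0$. Consequently, $V^I\le V$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
(a) We first show that $\Phi$ is a subsolution: for $b\ge1$ and $p\in[0,1]$,
\begin{equation}\label{eq:sub}
\Phi(b,v)\le p\,\Phi(b-1,v)+(1-p)\Phi(b,v+p).
\end{equation}
Write $\Gamma_b=\xi+\Gamma_{b-1}$ with $\xi$ exponential, and let $\ell=-\ln(1-p)\ge p$. The event $\xi\le\ell$ has probability $p$, and on it we use $\Gamma_b\ge\Gamma_{b-1}$. Given $\xi>\ell$, the variable $\Gamma_b$ has the law of $\ell+\Gamma_b$. As $f$ is nonincreasing, (\ref{eq:sub}) follows.

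After $m$ long jobs have started, no further job can start by time $t$. So every job completed by time $t$ is among the first $k^*$ and is not long. There are $n-W(t)$ such jobs, which gives $v_{k^*}\ge\mu(t,W(t))$. Thus $W(t)\ge f(v_{k^*})\ge\Phi(b_{k^*},v_{k^*})$. By (\ref{eq:sub}),
$$\Phi(b_{k^*},v_{k^*})-M=\Phi(m,0)+\sum_{k=1}^{k^*}\big(\bar\Phi_k-\Phi(b_{k-1},v_{k-1})\big)\ge\Phi(m,0).$$

(b) Condition on the policy's randomization and on the sizes of $j_1,\dots,j_{k-1}$. This determines $j_k$ and whether $k\le k^*$, while $X_{j_k}$ keeps its prior law. So each term of $M$ has mean zero. It follows that
$$\E W(t)\ge\E f(\Gamma_m)=\sum_{i\ge0}P(\Gamma_m<\mu(t,i))=\int_0^\infty Q(\mu(t,z))\,dz.$$
Integrate over $t$.
\end{IEEEproof}

Since $\varphi$ is nonincreasing,
\begin{equation}\label{eq:dyadic}
\sum_{z\text{ dyadic}}z\,\varphi(z)\le2V^I.
\end{equation}
Our benchmark is $\Lambda=V^L+V^I$, which satisfies $1\le\Lambda\le2V$.

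\subsection{Comparison with the Lagrangian Relaxation}
Neither bound suffices alone. Take $m=2$. If each job has size $1$ with probability $1/n$ and size $0$ otherwise, then $V^L=1$, while $V^I\ge Q(1/2)\,n/2$. If every job has size $1/n$, then $V^I\le1$, while $V\ge n/4$.

The next lemma links the two bounds. Either they pay for a delay $L$ of $r$ jobs directly, or machine time in the relaxed schedule has a high price. Call the pair $(r,L)$, with $r$ a level, \emph{critical} if $L>8t_r$ and $\mu(L/4,r/2)\le m-1$.

\begin{lemma}\label{lem:crit}
\begin{enumerate}
\item[(a)] If $(r,L)$ is not critical, then $L\lesssim t_r+\varphi(r/2)$.
\item[(b)] If $(r,L)$ is critical and $g=m-\mu(L/4,r)$, then $g\ge1$ and $\gamma(u)\le2g\,w(u)/r$ for all $u<t_r$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) If $\mu(L/4,r/2)>m-1$, then $\varphi(r/2)\ge Q(m-1)L/4\gtrsim L$ by Lemma \ref{lem:poi}(a) in Appendix \ref{app:poi}. Otherwise $L\le8t_r$.

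(b) Clearly $g\ge1$. Let $\theta$ be the $r$-th largest of the numbers $p_j(L/4)$. Then $\theta r/2\le\mu(L/4,r/2)-\mu(L/4,r)\le g$. For $u<t_r$ we have $2u<L/4$, so
$$y_j(u)p_j(2u)\ge\min(p_j(L/4),\theta)-\theta(1-y_j(u)).$$
Summing over $j$ gives $\gamma(u)\le g+\theta(w(u)-r)$. Since $w(u)>r/2$ and $\theta\le2g/r$, this is at most $2g\,w(u)/r$.
\end{IEEEproof}

\section{Practical Policy for General Distributions}\label{sec:policy}
We first choose, for each level, a set of jobs to postpone. With many machines these sets already give a good list. With few machines we add the conflict rule.

\subsection{The Postponed Jobs}
For $\theta>0$, the \emph{$\theta$-order} lists the jobs by decreasing quantile $\inf\{s\ge0:p_j(s)\le\theta\}$, with ties broken by index. Let $\rk_\theta(j)$ be the position of $j$ in it. For every $s$, the jobs with $p_j(s)>\theta$ form an initial segment of this order. A few such orders can therefore control many time scales at once.

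\begin{lemma}\label{lem:dom}
Let $\theta_-\le\theta_+$ be dyadic and let $z>0$. Suppose that $\rk_\theta(j)>2z$ for all $j\in F$ and all dyadic $\theta\in[\theta_-,\theta_+]$. If at most $z$ jobs have $p_j(s)>\theta_+$, then $p(F,s)\le\mu(s,z)+z\theta_-$.
\end{lemma}
\begin{IEEEproof}
Let $k=\lfloor z\rfloor$. Take the smallest dyadic $\theta\in[\theta_-,\theta_+]$ such that at most $k$ jobs have $p_j(s)>\theta$, and let $k'$ be their number. These $k'$ jobs are outside $F$. The values $p_j(s)$ of all other jobs sum to at most $\mu(s,z)+(k-k')\theta$. This proves the claim if $\theta=\theta_-$.

Otherwise more than $k$ jobs have $p_j(s)>\theta/2$. If at most $2k$ do, they are all outside $F$, and $p(F,s)\le\mu(s,z)$. If more do, then $F$ omits at least $2k-k'\ge2(k-k')$ of them besides the first $k'$. This removes a further $(k-k')\theta$ from the sum.
\end{IEEEproof}

For a level $r$, let $\beta_r$ be the smallest dyadic $\beta\ge n^{-2}$ such that
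\begin{equation}\label{eq:beta}
\mu(\beta,r/2)\le m\qquad\text{and}\qquad\kappa(\beta,r)-m\beta\le\beta\,(m-\mu(\beta,r)).
\end{equation}
Both conditions hold for $\beta=1$. Put $a_r=\beta_r/2^{\lceil\log_2\lambda\rceil}$.

\begin{lemma}\label{lem:beta}
$\sum_rr\,a_r\lesssim\Lambda$.
\end{lemma}
\begin{IEEEproof}
There are at most $\lambda$ levels, so it suffices to show $r\beta_r\lesssim\Lambda$. This is clear if $\beta_r<2n^{-2}$. Otherwise $\beta=\beta_r/2$ violates (\ref{eq:beta}). If $(r,4\beta)$ is not critical, use Lemma \ref{lem:crit}(a), Lemma \ref{lem:lag}(b) and (\ref{eq:dyadic}). If it is critical, the condition that fails is the second one. With $g=m-\mu(\beta,r)$, we obtain from (\ref{eq:frac}), Lemma \ref{lem:lag}(a) and Lemma \ref{lem:crit}(b) that
$$g\beta<\kappa(\beta,r)-m\beta\le G^*_{y(t_r)}\le2\int_0^{t_r}\gamma\le4gV^L/r.$$
\end{IEEEproof}

Fix a tolerance $\delta\in(0,\sqrt m\,]$. The \emph{orders of level $r$} are:
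\begin{enumerate}
\item the orders by decreasing $\E\min(X_j,a_r)$ and by decreasing $\E\min(X_j,\beta_r)$;
\item the order by decreasing $p_j(s)$, for each dyadic $s\in[a_r,\beta_r]$;
\item the $\theta$-order, for each dyadic $\theta\in[\delta/(2r),\,12\sqrt{m\lambda}/r]$.
\end{enumerate}
Each level has at most $d$ orders, where $d\lesssim\log\lambda+\log(\sqrt{m\lambda}/\delta)$. Let $H_r$ consist of the jobs that are among the first $2r'$ in some order of some level $r'\le r$. Put $B_r=J\setminus H_r$. Then $|H_r|\le4dr$, the sets $B_r$ grow as $r$ decreases, and $B_r$ is empty at the largest level.

\begin{lemma}[Properties of $B_r$]\label{lem:B}
Write $B=B_r$.
\begin{enumerate}
\item[(a)] $p(B,s)\le\mu(s/2,r)$ for $a_r\le s\le2\beta_r$. Moreover, $p(B,\beta_r)\le m$ and $G_B(2\beta_r)\le0$.
\item[(b)] $G_B(a_r)+\int_{a_r}^{2\beta_r}(p(B,s)-m)^+ds\le6\int_0^{t_r}\gamma$.
\item[(c)] For each $s\ge\beta_r$, either $Q(p(B,s))\le n^{-4}$ or $p(B,s)\le\mu(s,r)+\delta$.
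\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) The orders of the second kind give $p(B,s)\le\mu(s,r)$ for dyadic $s\in[a_r,\beta_r]$. Monotonicity in $s$ gives the first claim. The other two follow from (\ref{eq:beta}), since $G_B(2\beta_r)\le\kappa(\beta_r,r)-m\beta_r+\beta_r(\mu(\beta_r,r)-m)$.

(b) Let $y=y(t_r)$. By (\ref{eq:frac}), $G_B(a_r)\le G_y(a_r)\le G_y^*$. By (a) and (\ref{eq:frac}), the integral is at most $2G_y^*$. Apply Lemma \ref{lem:lag}(a).

(c) The extreme dyadic values in the third kind of order satisfy $\theta_-\le\delta/r$ and $\theta_+\ge6\sqrt{m\lambda}/r$. If at most $r$ jobs have $p_j(\beta_r)>\theta_+$, apply Lemma \ref{lem:dom}. Otherwise
$$p(B,s)\le\mu(\beta_r,r)\le\mu(\beta_r,r/2)-r\theta_+/2\le m-3\sqrt{m\lambda},$$
and Lemma \ref{lem:poi}(a) applies.
\end{IEEEproof}

\subsection{The Conflict Rule for Few Machines}
Assume $m\le\sqrt\lambda$ and take $\delta=1/4$, so that $d\lesssim\log\lambda$. Let $c$ be the smallest dyadic number that is at least $16d$. Let $A$ be the smallest dyadic number that is at least $C_0\sqrt\lambda\log_2\lambda$, where $C_0\ge8$ is an absolute constant fixed in Lemma \ref{lem:elig}.

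A \emph{phase} is a dyadic $x$ with $2c\le x<n$. For a phase $x$, put
$$R=x/A,\qquad z_0=x/A^2,\qquad\Theta_x=\Big\{\theta\text{ dyadic}:\frac{\eta}{2mAx}\le\theta\le\frac{8mA^2}{x}\Big\}.$$
Two distinct jobs $i,j$ are \emph{in $x$-conflict} if there are $\theta,\theta'\in\Theta_x$, within a factor $16mA^3$ of each other, such that
$$\rk_\theta(i)>z_0,\qquad\rk_{\theta'}(j)>z_0,\qquad\rk_\theta(i)\,\rk_{\theta'}(j)\le R^2.$$
Let $I_x$ consist of the jobs that have $\rk_\theta\le z_0$ for some $\theta\in\Theta_x$, together with the jobs that are in $x$-conflict with more than $x/(8m)$ others.

\medskip\noindent\textbf{Conflict policy.} Suppose that a machine is free and $U>0$ jobs have not started. If $U\le2c$, start any of them. Otherwise let $x$ be the phase with $x<U\le2x$. Start any unstarted job outside $H_{x/c}$ that, for every phase $x'\le x$, lies outside $I_{x'}$ and is not in $x'$-conflict with a running job.
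\medskip

\begin{lemma}\label{lem:elig}
If $C_0$ is large enough, such a job always exists.
\end{lemma}
\begin{IEEEproof}
We have $|\Theta_x|\lesssim\lambda/m+\log A$, and each $\theta$ has $O(\log A)$ admissible partners $\theta'$. Since $R^2/z_0=x$, a fixed pair $(\theta,\theta')$ creates at most $\sum_{z_0<k<x}R^2/k\lesssim R^2\log A$ conflicts. Counting the jobs with many conflicts and the jobs of small rank gives
$$|I_x|\lesssim(\lambda+m\log A)(\log A)^2\,x/A^2.$$
So $|I_x|\le x/8$ for a sufficiently large absolute $C_0$.

In phase $x$, the set $H_{x/c}$ excludes at most $x/4$ jobs, and the sets $I_{x'}$ together exclude at most $x/4$. Every running job started in a phase at least $x$, so it lies outside $I_{x'}$ for all $x'\le x$. The running jobs therefore exclude at most $m\sum_{x'\le x}x'/(8m)\le x/4$ jobs. The total is less than $U$.
\end{IEEEproof}

\begin{theorem}\label{thm:few}
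If $m\le\sqrt\lambda$, the conflict policy has cost $O(\sqrt\lambda\,(\log\lambda)^2)\,\Lambda$.
\end{theorem}
\begin{IEEEproof}
The cost is $1+\E\int U(t)\,dt$. No machine is idle while $U>0$, so the times with $U\le2c$ contribute at most $2c$. Let $D_x$ be the total time during which $x<U\le2x$. It remains to bound $\sum_xx\,\E D_x$.

Fix a phase $x$, and put $r=x/c$ and $B=B_r$. At every moment of this phase, $m$ jobs are running. They all lie in $B\setminus I_x$. No two are in $x$-conflict, because the later of the two started in a phase at least $x$ while the earlier was running.

Call a job \emph{marked} if at some moment of the phase it is the smallest running job, with ties broken by index. Let $Y_s$ be the number of marked jobs of size greater than $s$. Then
$$D_x\le\sum_{j\text{ marked}}X_j=\int_0^\infty Y_s\,ds.$$
Let $N_s(F)$ be the number of jobs in $F$ of size greater than $s$. A marked job is not among the $m-1$ largest jobs of $B$, so
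\begin{equation}\label{eq:crude}
Y_s\le(N_s(B)-m+1)^+.
\end{equation}
Call $s$ \emph{rare} if $s>\beta_r$ and $p(B,s)\le m/4$.

\emph{Step 1: the scales that are not rare.} For $s<a_r$ we use $\E Y_s\le p(B,s)$. For $s\ge a_r$, inequality (\ref{eq:crude}) and Lemmas \ref{lem:cmp} and \ref{lem:poi}(b) give
$$\E Y_s\le(p(B,s)-m)^++2m\,Q(p(B,s)).$$
By Lemma \ref{lem:B}(a),(b) and $\gamma\le m$, it follows that $\int_0^{\beta_r}\E Y_s\,ds\le ma_r+6mt_r+4m\varphi(r)$.

If $s>\beta_r$ is not rare, then $m/4<p(B,s)\le m$ and $s<2$. In the second case of Lemma \ref{lem:B}(c) we have $\mu(s,r)\ge m/8$, so $p(B,s)\le(1+2/m)\mu(s,r)$. In both cases Lemma \ref{lem:poi}(a) gives $Q(p(B,s))\le e^2Q(\mu(s,r))+n^{-4}$. Altogether,
\begin{equation}\label{eq:nonrare}
\int_{s\text{ not rare}}\E Y_s\,ds\lesssim m\,\big(a_r+t_r+\varphi(r)+n^{-2}\big).
\end{equation}

\emph{Step 2: the effect of the conflict rule.} Fix a rare $s$. Let $\nu$ be the point of $[\eta,m]$ closest to $\mu(s,z_0/4)$. Let $\theta_-$ be the largest dyadic number not above $\nu/(mAx)$, and let $\theta_+$ be the smallest dyadic number not below $4\nu/z_0$. Both are in $\Theta_x$, and $\theta_+/\theta_-\le16mA^3$. Define
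$$\rho(j)=\min\{\rk_\theta(j):\theta\in[\theta_-,\theta_+]\text{ dyadic}\},\qquad F_z=\{j\in B:\rho(j)>z\}.$$
Every job running in the phase has $\rho>z_0$. Any two that run together satisfy $\rho(i)\rho(j)>R^2$. Hence one of the following holds for the $m$ jobs running at a given moment:
\begin{itemize}
\item they all lie in $F_R$; or
\item for some dyadic $h\in[1,A/2]$, one lies in $E_h=F_{R/(2h)}\setminus F_{R/h}$ and the other $m-1$ lie in $F_{Rh}$.
\end{itemize}
If the smallest of these jobs has size greater than $s$, then so do all of them. Applying the argument for (\ref{eq:crude}) within $F_R$ and within each $E_h\cup F_{Rh}$, we get
$$Y_s\le(N_s(F_R)-m+1)^++\sum_h\Big[(N_s(F_{Rh})-m+1)^++N_s(E_h)\,\mathbf 1\{N_s(F_{Rh})\ge m-1\}\Big].$$
The sets $E_h$ and $F_{Rh}$ are disjoint, so their counts are independent. Their means sum to at most $m/4$. Write $Q_z=Q(p(F_z,s))$. By Lemmas \ref{lem:cmp} and \ref{lem:poi}(b),(c), the term indexed by $h$ has expectation
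$$\lesssim Q_{Rh}+\sqrt{Q_{Rh}\,Q_{R/(2h)}}\le2h\,Q_{Rh}+h^{-1}Q_{R/(2h)}.$$
The first term of the bound on $Y_s$ has expectation at most $2Q_R$. With $z$ ranging over the dyadic numbers in $[z_0,x]$, we conclude that
\begin{equation}\label{eq:cs}
\E Y_s\lesssim\sum_z\frac zR\,Q_z.
\end{equation}

\emph{Step 3: comparison with the dual bound.} We claim that for each such $z$,
\begin{equation}\label{eq:claim}
Q_z\lesssim Q(\mu(s,z/4))+A^{-2}Q(\nu).
\end{equation}
Suppose that more than $z/2$ jobs have $p_j(s)>\theta_+$. Then $\mu(s,z_0/4)\ge\mu(s,z/4)>z\theta_+/4\ge\nu$. This forces $\nu=m$, so $Q(\mu(s,z/4))\gtrsim1$ and (\ref{eq:claim}) holds.

Otherwise Lemma \ref{lem:dom} gives $p(F_z,s)\le\mu(s,z/2)+\nu/(mA)$. If $\mu(s,z/2)\ge\nu/A$, then $Q_z\le e\,Q(\mu(s,z/2))$ by Lemma \ref{lem:poi}(a). If not, then $\nu\le m$ gives
$$Q_z\le\frac{(2\nu/A)^m}{m!}\le\Big(\frac2A\Big)^me^\nu Q(\nu)\le\Big(\frac{2e}A\Big)^2Q(\nu).$$
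This proves (\ref{eq:claim}).

Now $Q(\nu)\le Q(\mu(s,z_0/4))+n^{-4}$ and $\sum_z(z/R)A^{-2}\le2z_0/R\le1$. So (\ref{eq:cs}) and (\ref{eq:claim}) yield
$$\E Y_s\lesssim\sum_z\frac zR\,Q(\mu(s,z/4))+n^{-4}.$$
We use this for $s\le n^2$. For $s>n^2$, inequality (\ref{eq:crude}) gives $\E Y_s\le2Q(1/s)\le s^{-2}$. Therefore
\begin{equation}\label{eq:rare}
\int_{s\text{ rare}}\E Y_s\,ds\lesssim\sum_z\frac zR\,\varphi(z/4)+n^{-2}.
\end{equation}

\emph{Step 4: summing over the phases.} Multiply (\ref{eq:nonrare}) and (\ref{eq:rare}) by $x=cr=AR$ and sum over $x$. By Lemma \ref{lem:lag}(b), Lemma \ref{lem:beta} and (\ref{eq:dyadic}), the terms from (\ref{eq:nonrare}) total $O(cm)\Lambda$. Each dyadic $z$ appears in (\ref{eq:rare}) for $O(\log A)$ phases, so those terms total $O(A\log A)\Lambda$. Finally, $cm+A\log A\lesssim\sqrt\lambda(\log\lambda)^2$.
\end{IEEEproof}

\subsection{The Gap between the Policy and the Dual Bound}
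When $m$ is large, only a few quantiles matter, and all of them can be handled by postponement. Take $\delta=\delta^*=\eta\sqrt{m/\lambda}/60$, so that $d\lesssim\lambda/m+\log\lambda$. The \emph{list policy} orders the jobs so that every $B_r$ is an initial segment. It starts the next job whenever a machine is free.

\begin{theorem}\label{thm:many}
The list policy has cost $O(\lambda/m+\log\lambda)\,\Lambda$.
\end{theorem}

Appendix \ref{app:many} proves this theorem. We use the conflict policy if $m\le\sqrt\lambda$ and the list policy otherwise.

\begin{corollary}[Main Result]\label{cor:main}
For every number of machines and all size distributions, there is a deterministic polynomial-time policy with expected total completion time
$$O\big(\sqrt{\log n}\,(\log\log n)^2\big)\,(V^L+V^I)\le O\big(\sqrt{\log n}\,(\log\log n)^2\big)\,V.$$
\end{corollary}
\begin{IEEEproof}
The cost bound follows from Theorems \ref{thm:info}--\ref{thm:many}. Each $\beta_r$ is found by testing $O(\log n)$ values. The policy needs only polynomially many sortings and the resulting conflict relations.
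\end{IEEEproof}

The policy does not compute $V^L$ or $V^I$. Its only run-time information is which jobs have started and which are still running.

\section{Examples}\label{sec:ex}
We give two families of instances with $m=2$, in which time is not rescaled. The first shows that a fixed list cannot achieve Corollary \ref{cor:main}. The second shows that the exponent $1/2$ is the best possible against our benchmark.

\subsection{The Limit of List Policies}
The logarithmic loss of lists is due to \cite{hwang}; we include a short instance for completeness. Let $K\ge2$ and $N=2^K$. There are $K$ groups of $N$ jobs. A job of group $k$ has size $4^k$ with probability $2^{-k}/N$, and size $0$ otherwise.

An adaptive policy can start the groups in the order $K,K-1,\dots,1$ until some job is positive. If that job is in group $k$, it runs the remaining jobs on the other machine in the group order $1,\dots,k$. This case has probability at most $2^{-k}$, and then the expected total waiting time is at most $2^{k+2}N$. Hence $V\le(4K+2)N$.

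In a fixed list, let $c_k$ be the number of jobs after the first half of group $k$. Then $\sum_kc_k\ge NK^2/4$. With probability $\gtrsim4^{-k}$, two jobs of that half are positive, and the $c_k$ later jobs wait until time $4^k$. So the time interval $(4^{k-1},4^k)$ contributes $\gtrsim c_k$ to the cost. Every list therefore costs $\Omega(K)\,V=\Omega(\log n)\,V$.

\subsection{The Limit of the Dual Bounds}
\begin{theorem}\label{thm:gap}
For infinitely many $n$ there are two-machine instances with $V\gtrsim\sqrt{\log n}\,(V^L+V^I)$.
\end{theorem}
\begin{IEEEproof}
Let $K\ge4$ be a perfect square and let $N=4^K$. For each integer $k\in(K,2K]$ there is a group of $N$ jobs, each of size $4^k$ with probability $2^{-k}/N$ and of size $0$ otherwise. There are also $KN$ \emph{mixed} jobs. A mixed job has size $4^k$ with probability $2^{-k}/(K^{3/2}N)$ for each such $k$, and size $0$ otherwise. Thus $n=2KN$, and the expected number of positive sizes is below $1/2$.

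Starting all jobs at time $0$ is a relaxed schedule, so $V^L=\sum_j\E X_j\le4N$. Let $4^k$ be the smallest possible size above $s$. Removing the groups $k,\dots,k+i-1$ shows that $\mu(s,z)\le2^{1-k}(2^{-i}+K^{-1/2})$ for $z\ge iN$. Since $Q(\nu)\le\nu^2/2$,
$$V^I\le\sum_k4^k\sum_{i=0}^{2K-1}N\,4^{1-k}(4^{-i}+1/K)\le14KN.$$

Now fix a policy and condition on its randomization. Let $T=4^{K+1}$, the smallest positive size. The \emph{null order} is the order of starts when all sizes are zero. \emph{Run $i$} is the execution when only job $i$ is positive; before time $T$ it does not depend on the value of $X_i$. Call $i$ \emph{slow} if at least $n/8$ jobs start at time $T$ or later in run $i$.

Consider the $(KN)^2$ pairs formed by a group job and a mixed job. Write each as $(i,j)$, where $i$ comes first in the null order. Put $\varepsilon=1/(2K^{3/2}N^2)$.

Suppose that $i$ is not slow and that $j$ is among the first $7n/8$ jobs of run $i$. Then $j$ starts after $i$ and before $T$ in that run. Let $k$ be the index of the group job in the pair. Consider the event that $X_i=X_j=4^k$ and all other sizes are zero. It has probability at least $\varepsilon4^{-k}$. On it the execution agrees with run $i$ until $j$ starts, and then at least $n/8$ jobs wait until time $4^k$. The event contributes at least $\varepsilon n/8$ to the cost.

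Suppose instead that $i$ is slow. The event that only $i$ is positive has probability at least $1/(NT)$, so it contributes at least $n/(8N)$. This is at least $\varepsilon n/8$ for each of the $KN$ pairs that contain $i$.

All these events are disjoint. At most $n^2/8=(KN)^2/2$ pairs fall in neither case. Hence $V\ge\frac12(KN)^2\varepsilon n/8=K^{3/2}N/16$, while $V^L+V^I\le18KN$.
\end{IEEEproof}

\section{Conclusion}\label{sec:con}
The Lagrangian bound accounts for the volume of work, and the information relaxation bound accounts for the chance that long jobs block every machine. Either can be off by a factor of order $n$, but the worst-case gap of their sum is $(\log n)^{1/2+o(1)}$. A simple adaptive policy attains this ratio for all distributions and any number of machines. By Theorem \ref{thm:gap}, a smaller exponent requires a stronger lower bound. The example suggests that such a bound should reflect the scheduler's uncertainty about how long a running job will last.

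\appendices
\section{Poisson Estimates}\label{app:poi}
Let $N_\nu$ be a Poisson variable with mean $\nu$, and let $q_k(\nu)=e^{-\nu}\nu^k/k!$. Then $Q'=q_{m-1}$. The first lemma is the Poisson case of an inequality of Bentkus \cite{bentkus}; we include its short proof.

\begin{lemma}\label{lem:cmp}
Let $S$ be a nonnegative constant plus a finite sum of independent $[0,1]$-valued variables, with $\E S\le\nu$. Then $\E(S-h)^+\le\E(N_\nu-h)^+$ for all real $h$, and $P(S\ge k)\le e\,P(N_\nu\ge k)$ for all integers $k\ge1$.
\end{lemma}
\begin{IEEEproof}
In the convex order, each summand is dominated by a Bernoulli variable, and hence by a Poisson variable, of the same mean. The constant is also dominated by a Poisson variable. The convex order is preserved by independent sums, which gives the first claim.

For the second, assume $\nu>0$. The sequence $P(N_\nu\ge i)$, $i\in\mathbb Z$, is log-concave. With $e^{-\alpha}=P(N_\nu\ge k+1)/P(N_\nu\ge k)$, it follows that $P(N_\nu>v)\le P(N_\nu\ge k)e^{-\alpha(v-k)}$ for all real $v$. Taking $h=k-1/\alpha$ gives $P(S\ge k)\le\alpha\E(N_\nu-h)^+\le e\,P(N_\nu\ge k)$.
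\end{IEEEproof}

\begin{lemma}\label{lem:poi}
\begin{enumerate}
\item[(a)] $Q(\nu)\le\nu^m/m!$ and $Q(m-1)\gtrsim1$. If $\xi\ge1$, then $Q(\xi\nu)\le\xi^mQ(\nu)$. If $\nu\le m-3\sqrt{m\lambda}$, then $Q(\nu)\le n^{-4}$.
\item[(b)] $\E(N_\nu-m+1)^+\le(\nu-m)^++2mQ(\nu)$. If $\nu\le m/4$, the left side is at most $2Q(\nu)$.
\item[(c)] If $\nu,\nu'\ge0$ and $\nu+\nu'\le m/4$, then $\nu'P(N_\nu\ge m-1)\lesssim\sqrt{Q(\nu)Q(\nu+\nu')}$.
\item[(d)] $Q(\nu+\delta^*)\le e\,Q(\nu)+n^{-4}$ for all $\nu\ge0$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) The first and third claims follow from $Q(\nu)=\int_0^\nu q_{m-1}$. The number $Q(m-1)$ is positive for every $m\ge2$ and tends to $1/2$. The last claim follows from the Chernoff bound $Q(\nu)\le\exp(-(m-\nu)^2/(2m))$.

(b) We have $\E[N_\nu;N_\nu\ge m]=\nu Q(\nu)+mq_m(\nu)\le(\nu+m)Q(\nu)$. If $\nu\le m/4$, then $q_{k+1}\le q_k/4$ for $k\ge m-1$. So the left side is at most $q_m\sum_{i\ge0}(i+1)4^{-i}\le2Q(\nu)$.

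(c) Assume $\nu>0$ and put $\xi=\nu'/\nu$. The same ratio bound gives $\nu'P(N_\nu\ge m-1)\le\frac43m\xi\,q_m(\nu)$. Also $q_m(\nu+\nu')=q_m(\nu)(1+\xi)^me^{-\nu'}$. So it suffices to show
$$m\xi\lesssim(1+\xi)^{m/2}e^{-\nu'/2}.$$
Note that $\nu'\le\frac m4\cdot\frac{\xi}{1+\xi}$. If $\xi\le1$, the right side is at least $(1+\xi)^{3m/8}\ge e^{m\xi/4}\ge m\xi/4$. If $\xi\ge1$, it is at least $\xi\,2^{m/2-1}e^{-m/8}\ge m\xi/10$.

(d) If $m\ge100\lambda$, let $\nu_0=m-4\sqrt{m\lambda}$. Otherwise let $\nu_0=m\delta^*\le m\eta/6$. In both cases $\delta^*(m-\nu_0)\le\nu_0$, and (a) gives $Q(\nu_0+\delta^*)\le n^{-4}$. For $z\ge\nu_0$ we have $(\ln q_{m-1})'(z)\le(m-\nu_0)/\nu_0\le1/\delta^*$, so $q_{m-1}(z+\delta^*)\le e\,q_{m-1}(z)$. Integrate over $[\nu_0,\nu]$; if $\nu<\nu_0$, the claim is immediate.
\end{IEEEproof}

The last lemma is a version of Hardy's inequality for the function $Q$. It uses $m\ge2$.

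\begin{lemma}\label{lem:hardy}
Let $\nu:[0,\infty)\to[0,m]$ be measurable and let $\bar\nu(L)=L^{-1}\int_0^L\nu$. Then
$$\int_0^\infty Q(\bar\nu(L))\,dL\lesssim\int_0^\infty Q(\nu(s))\,ds.$$
\end{lemma}
\begin{IEEEproof}
Put $k=m-1$ and $q=q_k$, and let $\sigma(v)$ be the measure of $\{s:\nu(s)>v\}$. The right side equals $\int_0^m\sigma(v)q(v)\,dv$. For $0<z\le m$, put
$$h(z)=\frac{z}{2(k-z)^++2\sqrt k}\le\min(z/2,\sqrt k).$$
If $\bar\nu(L)>z$, then $L\,h(z)\le\int_0^\infty(\nu(s)-z+h(z))^+ds=\int_{z-h(z)}^m\sigma$. Integrating this bound on $L$ against $q(z)$ shows that the left side is at most $\int_0^m\sigma(v)\psi(v)\,dv$, where
$$\psi(v)=\int_{\{0<z\le m:\ z-h(z)\le v\}}\frac{q(z)}{h(z)}\,dz.$$
It remains to show $\psi(v)\lesssim q(v)$.

Let $z^*\ge v$ be the largest point of the domain of integration. Then $v\ge z^*-h(z^*)$. On $[v,z^*]$ we therefore have $(\ln q)'\le(k-v)^+/v\le1/h(z^*)$, and so $q(z^*)\le e\,q(v)$. Integrating $q/h$ over all of $(0,z^*]$ gives
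$$\psi(v)\le2q(\min(z^*,k))+\frac2{\sqrt k}P(N_{z^*}\ge k).$$
Since $z^*\le k+1$, the first term is at most $2e\,q(z^*)$. For the second,
$$\frac{P(N_{z^*}\ge k)}{q(z^*)}\le\sum_{i\ge0}\prod_{l=0}^{i-1}\frac1{1+l/m}\lesssim\sqrt m,$$
because each factor with $l\ge\sqrt m$ is at most $1/(1+m^{-1/2})$.
\end{IEEEproof}

\section{Proof of Theorem \ref{thm:many}}\label{app:many}
\begin{IEEEproof}
Let $\tau_r$ be the first time at which all jobs of $B_r$ have started and a machine is free for the next job on the list. It is zero at the largest level. For the other levels, put $D_r=\tau_r-\tau_{2r}$. At most $|H_{2r}|\le8dr$ jobs wait during $[\tau_{2r},\tau_r)$, and at most $8d$ wait after $\tau_2$. So the cost is at most $1+8d+8d\sum_rr\,\E D_r$. We show that $\sum_rr\,\E D_r\lesssim\Lambda$.

\emph{Step 1: the duration of one batch.} Fix $r$, and write $B=B_r$ and $B'=B_{2r}$. Let $L_r$ be the smallest $L\ge a_r$ such that
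\begin{equation}\label{eq:Lr}
p(B,L)\le m\qquad\text{and}\qquad G_B(L)\le G^*_{B'}.
\end{equation}
By Lemma \ref{lem:B}(a), $L_r\le2\beta_r$. The point $s_0=\inf\{s\ge0:p(B',s)\le m\}$ maximizes $G_{B'}$, and $s_0\le L_r$.

Suppose that $D_r>L\ge L_r$. During $[\tau_{2r},\tau_{2r}+L)$, all machines run jobs of $B$, and at most $m$ of these jobs belong to $B'$. Hence
$$mL\le\sum_{j\in B\setminus B'}\min(X_j,L)+ms_0+\sum_{j\in B'}(\min(X_j,L)-s_0)^+.$$
Define $\nu(s)=m$ for $s<L_r$ and $\nu(s)=p(B,s)$ for $s\ge L_r$. After division by $L$, the right side above has mean
$$m+\frac{G_B(L)-G^*_{B'}}L\le m+\frac{G_B(L)-G_B(L_r)}L=\bar\nu(L).$$
Lemma \ref{lem:cmp} gives $P(D_r>L)\le e\,Q(\bar\nu(L))$. By Lemma \ref{lem:hardy},
$$\E D_r\lesssim L_r+\int_{a_r}^\infty Q(p(B,s))\,ds\lesssim L_r+\varphi(r)+n^{-2}.$$
For the last inequality we use Lemma \ref{lem:B}(a) on $[a_r,\beta_r]$, Lemmas \ref{lem:B}(c) and \ref{lem:poi}(d) on $[\beta_r,n^2]$, and $Q(1/s)\le s^{-2}$ beyond $n^2$. In view of (\ref{eq:dyadic}), it remains to bound $\sum_rrL_r$.

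\emph{Step 2: charging $L_r$ to the dual bounds.} Call $r$ \emph{hard} if $L_r>2a_r$ and $(r,L_r)$ is critical. The other levels contribute $O(\Lambda)$, by Lemmas \ref{lem:lag}(b), \ref{lem:crit}(a) and \ref{lem:beta}, together with (\ref{eq:dyadic}).

Let $r$ be hard and put $g_r=m-\mu(L_r/4,r)\ge1$. By Lemma \ref{lem:B}(a), $p(B_r,s)\le m-g_r$ on $[L_r/2,L_r]$. So on $[L_r/2,L_r)$ it is the second condition in (\ref{eq:Lr}) that fails. By continuity, $G_{B_r}(L_r)\ge G^*_{B_{2r}}$. Therefore
$$g_rL_r/2\le G_{B_r}(L_r/2)-G^*_{B_{2r}}.$$
We have $G^*_{B_{2r}}\ge0$, and $G^*_{B_{2r}}\ge G_{B_{r'}}(L_{r'}/2)$ for every hard $r'>r$. The displayed inequalities thus telescope. With Lemma \ref{lem:B}(b), we obtain for every hard $r$
\begin{equation}\label{eq:tele}
\sum_{\text{hard }r'\ge r}g_{r'}L_{r'}/2\le G_{B_r}(L_r/2)\le6\int_0^{t_r}\gamma.
\end{equation}

Define the multiplier $\pi(u)=\max\{r/g_r:r\text{ hard},\ t_r>u\}$, with value zero if the set is empty. By Lemma \ref{lem:crit}(b), $\pi(u)\gamma(u)\le2w(u)$. For each $h>0$, apply (\ref{eq:tele}) to the smallest hard level with $r/g_r>h$, if there is one. This gives
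$$\sum_{\text{hard }r:\ r/g_r>h}g_rL_r/2\le6\int_{\{u:\pi(u)>h\}}\gamma(u)\,du.$$
Integrating over $h$, we conclude that $\sum_{\text{hard }r}rL_r/2\le6\int_0^\infty\pi\gamma\le12V^L$.
\end{IEEEproof}

\end{document}
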